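\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title[Equilibrium states for rank 2 Weyl chamber flows]{Unique equilibrium states and the Kolmogorov property for rank 2 Weyl chamber flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

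\begin{abstract}
We study regular diagonal flows on compact quotients of semisimple Lie groups of real rank 2. The known uniqueness theorems for equilibrium states of these flows require the Bowen property, which fails for most smooth potentials because the center direction is two-dimensional. We prove that if a $C^{1+\beta}$ potential on the space of Weyl chambers has an equilibrium state of positive entropy, then this is its only equilibrium state, and it has the Kolmogorov property. It follows that every $C^{1+\beta}$ time change has a unique measure of maximal entropy. The main step shows that two orbits can be joined with center error $\eps$ while losing only a factor $\eps^{1+o(1)}$ in the partition sum.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group of real rank 2, with finite center and no compact factors. Let $\Gamma$ be a cocompact lattice and $X=\Gamma\backslash G$. Fix a Cartan subspace $\fa$ and a regular vector $H\in\fa$, and consider the flow $f_t(x)=x\exp(tH)$. Two examples to keep in mind are a compact quotient of $\mathrm{SL}_3(\R)$, with $H$ a diagonal matrix with distinct entries, and the product of the geodesic flows of two closed hyperbolic surfaces. For an Anosov geodesic flow, every H\"older potential has a unique equilibrium state \cite{BR}. Extending this theory to higher rank is a basic problem in the thermodynamic formalism of partially hyperbolic systems. We solve it in rank 2 for smooth potentials whose equilibrium states do not all have zero entropy.

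We need a little notation. The centralizer of $H$ is $Z=M\times A$, where $A=\exp\fa$ and $M$ is compact. The quotient $X/M$ is the space of Weyl chambers. By a \emph{smooth potential} we mean a function $\ph\in C^{1+\beta}(X)$, for some $\beta\in(0,1]$, which is invariant under the identity component of $M$. In both examples above $M$ is finite, so the invariance condition is empty. An \emph{equilibrium state} is an invariant probability measure which maximizes $h_\mu(f_1)+\int\ph\,d\mu$. Equilibrium states exist, and the maximum is the pressure $P=P(\ph)$.

\begin{thmx}\label{thmA}
Let $\ph$ be a smooth potential. If some equilibrium state for $\ph$ has positive entropy, then it is the unique equilibrium state, and it has the Kolmogorov property.
\end{thmx}

The hypothesis is also necessary for the conclusion, since a nontrivial $K$-flow has positive entropy. It holds whenever $\sup\ph-\inf\ph$ is less than the topological entropy. Compact group extensions preserve entropy, so the theorem also holds for all $C^{1+\beta}$ potentials on $X/M$. Nothing is assumed about the arithmetic of $\Gamma$, and $X$ may contain closed invariant homogeneous submanifolds of positive entropy.

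Earlier results restrict the behavior of the potential in the center direction. Carrasco and Rodriguez Hertz \cite{CRH} treat regular elements of higher rank Anosov actions, for the geometric potential and for potentials which are constant on the orbits of the action. In our setting these potentials are all constant. Climenhaga, Pesin and Zelerowicz \cite{CPZ} assume the Bowen property. Here this forces $\int\ph\,d\nu$ to be unchanged when any invariant measure $\nu$ is translated by $A$. For frame flows, Spatzier and Visscher \cite{SV} and Wang and Wu \cite{WW} take potentials which are constant on the fibers. For the product of a rank 1 geodesic flow with itself, Call and Thompson \cite{CT} treat potentials of the form $\psi(x)+\psi(y)$. For hyperbolic surfaces, Theorem \ref{thmA} allows the two coordinates to interact.

For time changes, the entropy hypothesis holds automatically.

\begin{thmx}\label{thmB}
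Let $\tau$ be a positive smooth potential. Then the flow on $X$ generated by the vector field $H/\tau$ has a unique measure of maximal entropy.
\end{thmx}

We now describe the argument. If there were two ergodic equilibrium states, we could build orbits which alternate between them in blocks of length about $T$. The freedom to choose a switching time multiplies the partition sum by about $T$, so we obtain a contradiction if a switch costs a factor much smaller than $T$. The same balance underlies Pavlov's work on specification with logarithmic gaps in expansive systems \cite{Pa}. In our setting, a switch displaces the next block in the direction of $A$ transverse to the flow, and this displacement never decays. We call it the \emph{lag}. For a smooth potential, a lag of size $\eps=T^{-1/(1+\beta)}$ is harmless if it has the right sign. Exponential mixing achieves this precision at a cost $\eps^{-C}$, but $C$ is large and depends on $\ph$.

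The main point is to lower $C$ to any number greater than $1$. We do this by joining the two blocks through a bounded number of random orbit segments drawn from an equilibrium state of positive entropy. These segments cost almost nothing, and the distribution of their total lag has dimension close to $1$. The proof of this uses the multiscale Berry--Esseen argument of Hochman \cite{Ho}; see also \cite{LMP}. Large dimension alone does not allow us to hit a prescribed value. We therefore add two segments whose lag has a small amount of Fourier decay, which we obtain from Dolgopyat's method \cite{Do} in the form given by Dyatlov and Jin \cite{DJ}. Finally, we run the switching argument in the fibers of $X\times X$. This gives the $K$-property through Ledrappier's product argument \cite{Le}, which was developed for flows in \cite{CT}.

Section \ref{s.back} contains background, and \S\ref{s.glue} contains the gluing lemmas. We study the distribution of the lag in \S\ref{s.lag} and prove the main pressure estimate in \S\ref{s.est}. In \S\ref{s.unique} we prove Theorems \ref{thmA} and \ref{thmB} and discuss the limits of the method.

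\section{Background}\label{s.back}

\subsection{Setting}
Write $a=\exp H$, $f=f_1$ and $\Phi_L(x)=\int_0^L\ph(f_tx)\,dt$. Averaging over the flow shows that $(f,\Phi_1)$ has pressure $P$, so equilibrium states for the flow are equilibrium states for $(f,\Phi_1)$. We work with $f$ from now on, and write $h(\cdot)$ for entropy. The letter $C$ denotes constants which depend only on $G,\Gamma,H,\ph$. Unless we say otherwise, the symbols $O$ and $o$ may also depend on any parameter fixed before the large parameter $n$ or $T$.

Order the roots so that the positive ones are positive on $H$. Let $\fs$ and $\fu$ be the sums of the positive and of the negative root spaces, with groups $S$ and $U$. Then $\mathfrak g=\fu\oplus\fz\oplus\fs$. Let $\vartheta$ be the Cartan involution. We use the associated inner product on $\mathfrak g$, for which $\operatorname{ad}H$ is symmetric, and the resulting left-invariant metrics on $G$ and $X$. Put $|g|=d(e,g)$. Let $\lambda_0>0$ be the smallest value of a simple root on $H$. We have $f^t(xg)=f^t(x)a^{-t}ga^t$, and
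\[
|a^{-t}sa^t|\le Ce^{-\lambda_0t}|s|,\qquad |a^tua^{-t}|\le Ce^{-\lambda_0t}|u|
\]
for $t\ge0$, $s\in S$ and $u\in U$ with $|s|,|u|\le1$.

To \emph{correct $y$ at time $t$ by $u\in U$} means to replace $y$ by $ya^tua^{-t}$. This replaces $f^ty$ by $(f^ty)u$. Suppose that we make any number of corrections of size at most $\delta\le 1$, at distinct integer times $\ge t$. Summing a geometric series shows that the orbit on $[0,t]$ moves by at most $C\delta$, and that the integral of $\ph$ over any subinterval of $[0,t]$ changes by at most $C\delta$. We use this without comment.

Complete $H$ to a basis $H,Y$ of $\fa$. Define a homomorphism $\chi\colon Z\to\R$ by $\chi(m\exp(sH+tY))=t$ for $m\in M$. For $s\in S$ and $c\in Z$ close to $e$,
\begin{equation}\label{e.center}
|\Phi_L(xsc)-\Phi_L(x\exp(\chi(c)Y))|\le C .
\end{equation}
Since $\exp(tY)$ commutes with the flow, Taylor's theorem gives
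\begin{equation}\label{e.taylor}
\Phi_L(x\exp(tY))\ge\Phi_L(x)+t\,(Y\Phi_L)(x)-CL|t|^{1+\beta}.
\end{equation}

The map $f$ is exponentially mixing for Haar measure: there are $l$ and $\eta>0$ such that the correlation of $g_1$ and $g_2\circ f^m$ is at most $Ce^{-\eta m}\|g_1\|_{C^l}\|g_2\|_{C^l}$. See \cite[\S2.4]{KM}, and \cite{KS} for the spectral gap in products. Applying this to bump functions gives
\begin{equation}\label{e.mix}
f^mB(p,r)\cap B(q,r)\ne\emptyset\quad\text{for all }p,q\in X,\ r\le\tfrac12,\ m\ge C\log(1/r).
\end{equation}

\subsection{Partition sums}
Let $d_L(x,y)=\max_{0\le j\le L}d(f^jx,f^jy)$. A set is \emph{$(L,\delta)$-separated} if distinct points have $d_L$-distance at least $\delta$.

\begin{lem}\label{l.cover}
There is $\delta_0>0$ such that, for every $\delta>0$, the size of an $(L,\delta)$-separated subset of a closed $d_L$-ball of radius $2\delta_0$ is bounded independently of $L$ and of the ball.
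\end{lem}

\begin{proof}
Take $\delta_0$ much smaller than the injectivity radius. Two points of the ball can be written $y$ and $y\exp w$, where $\Ad(a^{-j})w$ is small for all $0\le j\le L$. The function $j\mapsto\|\Ad(a^{-j})w\|^2$ is convex. So the $d_L$-distance of the two points is at most $C$ times the larger of their distances at times $0$ and $L$. The lemma follows from compactness of $X\times X$.
\end{proof}

For $E\subset X$, define
\[
\Lambda_L(E)=\sup\Big\{\sum_{x\in\cE}e^{\Phi_L(x)}:\ \cE\subset E\text{ is $(L,\delta_0)$-separated}\Big\}.
\]
We call the sum the \emph{weight} of $\cE$. By Lemma \ref{l.cover} and a greedy coloring, an $(L,\delta)$-separated set is a union of boundedly many $(L,\delta_0)$-separated sets. Hence separated sets at any fixed scale give lower bounds for $\Lambda_L$, up to a constant.

The lemma also shows that $f$ is entropy expansive at scale $\delta_0$. So are $f^L$ and $f^L\times f^L$, in the metrics induced by $d_L$. By \cite[Theorem 3.5]{Bo72}, finite partitions of diameter at most $\delta_0$ compute the entropy of every invariant measure of these maps. In particular, entropy is upper semicontinuous and equilibrium states exist.

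Following Bowen \cite{Bo74}, choose a maximal $(L,\delta_0/2)$-separated set and a Borel partition $\cA_L$ with one atom inside the $d_L$-ball of radius $\delta_0/2$ about each of its points.

\begin{lem}\label{l.adapted}
The following hold for all $L\ge1$.
\begin{enumerate}
\item If $\nu$ is a probability measure on $X$ and $\nu(E)=p>0$, then
\[
H_\nu(\cA_L)+\int\Phi_L\,d\nu\le p\log\Lambda_L(E)+(1-p)\log\Lambda_L(X)+C .
\]
\item If $\omega=\int\delta_x\times\omega^x\,d\mu(x)$ is $(f\times f)$-invariant, then
\[
\int H_{\omega^x}(\cA_L)\,d\mu(x)\ge L\,(h(\omega)-h(\mu)).
\]
\item $\Lambda_L(X)\ge e^{LP-C}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{l.cover}, a set with at most one point in each atom is a union of $C$ separated sets. So $\sum_{B\in\cA_L}\sup_{B\cap E}e^{\Phi_L}\le C\Lambda_L(E)$. Conditioning on $E$ and its complement lowers entropy by at most $\log2$, and Jensen's inequality gives (1).

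For any finite partition $\mathcal R$ refining $\cA_L$,
\[
Lh(\omega)=h_\omega(f^L\times f^L,\mathcal R\times\cA_L)\le Lh(\mu)+H_\omega(X\times\cA_L\mid\mathcal R\times X).
\]
Letting $\mathcal R$ increase to the partition into points gives (2). For (3), apply (1) and (2) with $\omega=\mu\times\mu$, where $\mu$ is an equilibrium state.
\end{proof}

\subsection{The $K$-property}\label{s.K}
An ergodic measure $\mu$ has the $K$-property for $f$ when its Pinsker algebra $\Pi$ is trivial. If $\mu$ is flow-invariant, it then has the $K$-property for every $f_t$ with $t\ne0$ \cite[\S2.3]{CT}. Ledrappier's argument \cite{Le} rests on the following fact. The relatively independent joining $\mu\times_\Pi\mu$ has entropy $2h(\mu)$, and it equals $\mu\times\mu$ only if $\Pi$ is trivial.

\section{Gluing orbit segments}\label{s.glue}

We write $(x,L)$ for the orbit segment from $x$ to $f^Lx$.

\subsection{Gluing with logarithmic gaps}

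\begin{lem}\label{l.steer}
There is $C_0$ with the following property. Let $0<r\le\delta$ be small and let $m\ge C_0\log(1/r)$. Take $p\in X$, orbit segments $(q_j,L_j)$, and elements $v_j\in U$ with $|v_j|\le\delta$, for $1\le j\le J$. Put $t_1=0$ and $t_{j+1}=t_j+m+L_j$. Then there are $u_j\in U$ with $|u_j|\le r$ such that
\[
y=p\prod_{j=1}^Ja^{t_j}v_ju_ja^{-t_j}\quad\text{satisfies}\quad d_{L_j}(f^{t_j+m}y,q_j)\le C\delta\quad\text{for all }j.
\]
Each $u_j$ depends only on $p$ and the data of index at most $j$. The same holds for $f^{-1}$, with $S$ in place of $U$.
\end{lem}

\begin{proof}
Given $p',q\in X$, use \eqref{e.mix} to find $g,g'$, of size at most a small constant times $r$, with $f^m(p'g)=qg'$. Write $g=u'zs$ in $UZS$, and then write $g'a^{-m}(zs)^{-1}a^m=s'z'u''$ in $SZU$. The element $u=u'a^m(u'')^{-1}a^{-m}$ has size at most $r$, and $f^m(p'u)=qs'z'$. The forward orbit of this point stays within $Cr$ of that of $q$.

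Now start with $y=p$. At step $j$, apply this with $p'=(f^{t_j}y)v_j$ and $q=q_j$, and correct $y$ at time $t_j$ by $v_ju_j$.
\end{proof}

\begin{lem}\label{l.crude}
There is $C_1$ such that, for all $L\ge2$:
\begin{enumerate}
\item $\Lambda_L(X)\le L^{C_1}e^{LP}$;
\item if $p,q\in X$, $r\le\frac12$ and $L\ge C_1\log(L/r)$, then
\[
\Lambda_L\big(B(p,r)\cap f^{-L}B(q,r)\big)\ge(r/L)^{C_1}e^{LP}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use Lemma \ref{l.steer} with all $v_j=e$. For (1), take an $(L,\delta_0)$-separated set of weight $w$. Glue $J$ of its segments in all possible ways, with precision a small constant times $1/L$, so that $m\le C\log L$. The result is $(J(L+m),\delta_0/2)$-separated and has weight at least $(we^{-Cm})^J$. Letting $J\to\infty$ gives $\log w\le(L+m)P+Cm$.

For (2), use precision a small constant times $r/L$. Start at $p$, follow a segment of length $L-2m$, and finish with $(q,0)$. Then sum over a separated set provided by Lemma \ref{l.adapted}(3).
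\end{proof}

\subsection{The lag}
Every $g$ close to $e$ can be written uniquely as $g=u\,z(g)\,s$ with small $u\in U$, $z(g)\in Z$ and $s\in S$. Define the \emph{lag} $\Delta(g)=-\chi(z(g))$. This is a smooth function near $e$. If $y=xg$ with $g$ small, we call $g$ the \emph{jump} from $x$ to $y$, and we write $\Delta(x,y)=\Delta(g)$.

\begin{lem}\label{l.shadow}
Let $(x_i,L_i)$, $0\le i\le K$, be orbit segments with $L_0=L_K=0$ and all other $L_i\ge L$. Let $g_i$ be the jump from $f^{L_{i-1}}x_{i-1}$ to $x_i$, and put $t_i=\sum_{j<i}L_j$. Suppose that $\max|g_i|$, $\sum|z(g_i)|$ and $Ke^{-\lambda_0L}$ are all at most a small number $\delta$. Then there are $u\in U$, $s\in S$ and $c\in Z$, each of size at most $C\delta$, such that $y=x_0u$ satisfies
\[
f^{t_K}y=x_Ksc,\qquad\Big|\chi(c)-\sum_i\Delta(g_i)\Big|\le CKe^{-\lambda_0L}.
\]
Moreover, $d_{L_i}(f^{t_i}y,x_i)\le C\delta$ for each $i$, and
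\[
|\Phi_{L_i}(f^{t_i}y)-\Phi_{L_i}(x_i)|\le C+CL_i\Big(\sum_{j\le i}|z(g_j)|+Ke^{-\lambda_0L}\Big).
\]
\end{lem}

\begin{proof}
We construct $y_i\in x_0U$ with $f^{t_i}y_i=x_is_ic_i$, where $s_i\in S$ and $c_i\in Z$. Start with $y_0=x_0$. Given $y_i$, put $\tilde s=a^{-L_i}s_ia^{L_i}$, so that $|\tilde s|\le Ce^{-\lambda_0L}$. Write $\tilde s^{-1}g_{i+1}=uzs$. Then
\[
f^{t_{i+1}}y_i=x_{i+1}\,s^{-1}z^{-1}u^{-1}c_i .
\]
Correct $y_i$ at time $t_{i+1}$ by $c_i^{-1}uc_i$. This gives $y_{i+1}$, with $s_{i+1}=s^{-1}$ and $c_{i+1}=z^{-1}c_i$. Since $d(z,z(g_{i+1}))\le Ce^{-\lambda_0L}$, we obtain
\[
|c_i|\le\sum_{j\le i}|z(g_j)|+CKe^{-\lambda_0L},
\]
together with the estimate for $\chi(c_K)$. All the corrections and all the $s_i$ have size at most $C\delta$. The remaining claims follow for $y=y_K$, because $\ph$ is Lipschitz.
\end{proof}

Extend $d\chi$ to $\mathfrak g$ by setting it equal to zero on $\fu\oplus\fs$. For small $\sigma\in S$ and $w\in\fu$, right $S$-invariance of $\Delta$ gives
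\begin{equation}\label{e.deriv}
\ell_\sigma(w):=\frac d{dt}\Big|_{t=0}\Delta(\sigma\exp tw)=-d\chi(\Ad(\sigma)w).
\end{equation}

\begin{lem}\label{l.span}
If $w\ne0$ lies in the root space of $-\alpha$, with $\alpha$ simple, then $d\chi([\vartheta w,w])\ne0$. The functionals $\ell_\sigma$, with $\sigma$ in any neighborhood of $e$ in $S$, span $\fu^*$.
\end{lem}

\begin{proof}
For any root vector $w\neq0$ of $-\alpha$, the bracket $[\vartheta w,w]$ is a nonzero multiple of the coroot $H_\alpha\in\fa$. If $\alpha$ is simple, the other simple root is nonpositive on $H_\alpha$. Thus $H_\alpha\notin\R H$, which proves the first claim.

The right side of \eqref{e.deriv} is polynomial in $\log\sigma$. So the common kernel of the $\ell_\sigma$ is
\[
\{w\in\fu:\ d\chi(\Ad(\sigma)w)=0\text{ for all }\sigma\in S\}.
\]
This space is $\Ad(A)$-invariant. If it is nonzero, it contains a root vector $w$, and $d\chi$ vanishes on all iterated brackets of $w$ with elements of $\fs$. The simple root spaces generate $\fs$, and $[\vartheta w,w]\ne0$. Hence some simple root vector has nonzero bracket with $w$. Lowering the height of the root in this way, we reach a nonzero vector $w'$ as in the first claim. Then $d\chi([\vartheta w',w'])=0$, a contradiction.
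\end{proof}

\section{The distribution of the lag}\label{s.lag}

In this section and the next, $n$ is a large integer, and
\[
\eps=e^{-n},\qquad r=e^{-\sqrt n},\qquad n_0=\lceil3n/\lambda_0\rceil .
\]

\subsection{Lags with large dimension}
Let $d=\dim\fu$. Fix small $\sigma_1,\dots,\sigma_d\in S$ such that the $\ell_{\sigma_i}$ form a basis of $\fu^*$, and extend this sequence periodically.

\begin{prop}\label{p.spread}
Let $\mu$ be $f$-ergodic with $h(\mu)>0$, let $X_N$ be Borel sets with $\mu(X_N)\to1$, and let $\kappa>0$. There is a multiple $k$ of $d$ with the following property. For every large $n$, there are $N$ with $n_0\le N=O(n)$ and a Borel set $E\subset X_N$ such that:
\begin{enumerate}
\item $\mu(E)\ge e^{-o(n)}$, and both $E$ and $f^NE$ have diameter at most $r$.
\item Let $p_i,q_i\in X$ for $1\le i\le k$. Suppose that, for every $x\in E$, the jump from $p_i$ to $x$ is within $\sqrt r$ of $\sigma_i$, and $d(f^Nx,q_i)\le\sqrt r$. Let $x_1,\dots,x_k$ be independent with law $\mu_E=\mu(\cdot\mid E)$. Then the law of
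\[
\Sigma=\sum_{i=1}^k\big(\Delta(p_i,x_i)+\Delta(f^Nx_i,q_i)\big)
\]
dominates a measure of total mass at least $\frac12$ which gives mass at most $\eps e^{\kappa n}$ to every interval of length $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\kappa<1$. Put $\kappa_0=\kappa/40$.

\emph{Step 1: a direction in which $\mu$ has variance.}
Take a measurable partition $\xi$ subordinate to the $U$-orbits, with atoms of uniformly bounded size, such that $f^{-1}\xi$ refines $\xi$. For example, take $\bigvee_{j\ge0}f^j\xi'$, where $\xi'$ cuts a fine finite partition with thin boundaries into local $U$-plaques. Then $H_\mu(f^{-1}\xi\mid\xi)=h(\mu)$ by \cite[Lemma 3.1.2 and Corollary 5.3]{LY}. So the conditional measures $\mu_x$ on the atoms of $\xi$ are not almost all Dirac masses.

Let $\fu_\lambda$ be the eigenspace of $\Ad(a)$ with eigenvalue $e^{-\lambda}$, and let $U_{\ge\lambda}$ be the group with Lie algebra $\bigoplus_{\lambda'\ge\lambda}\fu_{\lambda'}$. Fix the largest $\lambda$ such that $\mu_x$ is carried by $xU_{\ge\lambda}$ for almost every $x$. Let $\pi(u)$ be the $\fu_\lambda$-component of $\log u$. This is a homomorphism on $U_{\ge\lambda}$. The group $U$ acts freely on $X$, so we may put $F_x(xu)=\pi(u)$. By maximality of $\lambda$, the variance of $F_x$ under $\mu_x$ is positive for all $x$ in a set $B$ of positive measure.

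If the corresponding variance vanishes on an atom of $f^q\xi$, it vanishes on almost every atom of $f^i\xi$ inside it, for $0\le i\le q$. Hence it is positive almost everywhere on $\bigcup_{i=0}^qf^iB$. By ergodicity, after replacing $\xi$ by $f^q\xi$ for a large $q$, there is $v>0$ such that
\[
B_v=\{x:\operatorname{Var}_{\mu_x}F_x\ge v\}\quad\text{has measure at least }1-\kappa_0 .
\]
The functions $F_x$ are still uniformly bounded on atoms.

Write $\xi_j=f^{-j}\xi$. Almost every $x'\in\xi_j(x)$ has the form
\begin{equation}\label{e.disp}
x'=x\exp w,\qquad w=e^{-\lambda j}\big(F_{f^jx}(f^jx')+o(1)\big),
\end{equation}
where the error tends to zero uniformly as $j\to\infty$.

\emph{Step 2: the choice of $N$ and $E$.}
We will choose a large integer $m$, and then a much larger integer $D$. Let $\mathcal Y$ be a partition of $X$ into at most $e^{Cn}$ sets of diameter at most $\eps$. The sequence
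\[
e(N)=H_\mu(f^{-N}\mathcal Y\mid\xi)=H_\mu(\mathcal Y\mid f^N\xi)
\]
is nondecreasing and bounded by $Cn$. So there is $N\in\{n_0,2n_0,\dots,Dn_0\}$ with $e(N)-e(N-n_0)\le Cn/D$.

Let $\mathcal V$ be a partition with $e^{O(\sqrt n)}$ atoms which records $x$ and $f^Nx$ to precision $r$, and whether $x\in X_N$. Put $\cW=\mathcal V\vee f^{-N}\mathcal Y$. Then
\begin{equation}\label{e.info}
H_\mu(\cW\mid\xi)-H_\mu(\cW\mid\xi_{n_0})\le Cn/D+O(\sqrt n).
\end{equation}

A \emph{stage} is a multiple $j$ of $m$ with $0<j\le n/\lambda$. For a stage $j$ and a point $x$, consider the conditional distribution of the $\xi_{j+m}$-atom given $\xi_j(x)$, and its conditional distribution given $(\xi_j\vee\cW)(x)$. Let $t_j(x)$ be the total variation distance between them. By Pinsker's inequality,
\[
\int t_j^2\,d\mu\le H_\mu(\cW\mid\xi_j)-H_\mu(\cW\mid\xi_{j+m}).
\]
By \eqref{e.info}, the average of the right side over all stages is at most $Cm/D+o(1)$.

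The function $x'\mapsto F_{f^jx}(f^jx')$ is bounded, and its essential oscillation on a $\xi_{j+m}$-atom is at most a constant times $e^{-\lambda m}$. So there is $\eta>0$ with the following property for all large $m$. If $f^jx\in B_v$ and $t_j(x)\le\eta$, then this function has variance at least $v/2$ on $(\xi_j\vee\cW)(x)$. In this case we say that $x$ is \emph{good at stage $j$}. For $D$ large, the average over stages of the measure of the points which are not good is at most $2\kappa_0$.

The atoms of $\mathcal V$ which lie in $X_N$ and have measure at least $1/(4\#\mathcal V)$ have total measure at least $\frac12$. So for one of them, say $E$, the same average taken with respect to $\mu_E$ is at most $4\kappa_0$. This set satisfies (1). Call a stage \emph{useful} if the good points have $\mu_E$-measure at least $\frac12$. At most a fraction $8\kappa_0$ of the stages are not useful.

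\emph{Step 3: the entropy gained at a useful stage.}
Put $k=d\lceil e^{2\lambda m}\rceil$ and $\Sigma'=\sum_i\Delta(p_i,x_i)$. In this step, $C'$ denotes constants which do not depend on $m$, $D$ or $n$. Let $\cF_j$ be the $\sigma$-algebra which records the $(\xi_j\vee\cW)$-atom of each $x_i$. Given $\cF_j$, the $x_i$ are independent. Their conditional laws are those of $\mu$, because $E$ is a union of atoms of $\cW$.

For small $w\in\fu$ with $x,x\exp w\in E$, we have
\[
\Delta(p_i,x\exp w)-\Delta(p_i,x)=\ell_{\sigma_i}(w)+o(\|w\|).
\]
We discard a bounded number of initial stages, so that \eqref{e.disp} applies. Given $\cF_j$, each summand of $\Sigma'$ then has oscillation at most $C'e^{-\lambda j}$.

Let $j$ be useful. The $\ell_{\sigma_i}$ form a basis. So at a good point, the conditional variance of $\Delta(p_i,\cdot)$ is at least $e^{-2\lambda j}/C'$ for all $i$ in some residue class modulo $d$. One residue class has this property with $\mu_E$-probability at least $1/(2d)$. By Chebyshev's inequality,
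\[
\operatorname{Var}(\Sigma'\mid\cF_j)\ge ke^{-2\lambda j}/C'\quad\text{with probability at least }1-C'/k .
\]
On this event, the Berry--Esseen theorem shows that $\Sigma'$ lies in any given interval of length $e^{-\lambda j}$ with conditional probability at most $C'/\sqrt k$.

Let $\cD_j$ record which dyadic interval contains $\Sigma'$, at the dyadic length in $(e^{-\lambda j}/2,e^{-\lambda j}]$. We have shown that $H(\cD_j\mid\cF_j)\ge\lambda m-C'$. On the other hand, the conditional standard deviation of $\Sigma'$ is at most $C'\sqrt k\,e^{-\lambda j}\le C'e^{-\lambda(j-m)}$. Therefore $H(\cD_{j-m}\mid\cF_j)\le C'$. Let $\cF\subset\cF_j$ record only the $\cW$-atoms. Then
\[
H(\cD_j\mid\cD_{j-m}\vee\cF)\ge H(\cD_j\mid\cF_j)-H(\cD_{j-m}\mid\cF_j)\ge\lambda m-C'.
\]

\emph{Step 4: conclusion.}
Sum over the useful stages. If $m$ is large, the entropy of $\Sigma'$ at scale $\eps$, conditioned on $\cF$, is at least $(1-9\kappa_0)n$. The difference $\Sigma-\Sigma'$ has oscillation $O(\eps)$ on each atom of $\cF$. So the entropy of $\Sigma$ for the grid of intervals of length $\eps$ is at least $(1-10\kappa_0)n$.

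We have $|\Sigma|\le1$. Let $p$ be the total mass of the grid intervals whose mass exceeds $e^{-(1-30\kappa_0)n}$. The same entropy is at most $p(1-30\kappa_0)n+(1-p)n+O(1)$. Hence $p\le\frac12$ for large $n$. Removing these intervals gives the measure required in (2).
\end{proof}

\subsection{Lags with Fourier decay}
The next lemma is a version of \cite[Theorem 1]{DJ} for binary trees, and the proof follows the induction used there.

\begin{lem}\label{l.fup}
For $0<\rho\le1/128$ there is $c\in(0,1]$ with the following property. Let $\Psi\colon\{0,1\}^J\times\{0,1\}^J\to\R$ and $B>0$. Suppose that
\[
B\rho^{i+j}\le|\Psi(\omega,\eta)-\Psi(\omega',\eta)-\Psi(\omega,\eta')+\Psi(\omega',\eta')|\le2B\rho^{i+j}
\]
whenever $\omega,\omega'$ first differ in position $i$ and $\eta,\eta'$ first differ in position $j$. Then, for $(\omega,\eta)$ uniformly distributed,
\[
|\EE\,e^{\mathrm ib\Psi}|\le2(B|b|)^{-c}\quad\text{whenever }0<B|b|\le\rho^{-J}.
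\]
\end{lem}

\begin{proof}
We may assume that $B|b|>1$. Choose $0\le m\le J$ with $t=B|b|\rho^{m+1}\in(\rho,1]$. Conditioning on the later digits, we may assume that $J=m$. For a word $W$, let $\eta_W$ be $W$ followed by zeros, and put
\[
F_W(\omega)=\EE\big[e^{\mathrm ib(\Psi(\omega,\eta)-\Psi(\omega,\eta_W))}\bigm|\eta\text{ begins with }W\big].
\]
For a word $I$, let $\|F\|_I$ be the least $R$ such that
\[
|F(\omega)|\le R,\qquad|F(\omega)-F(\omega')|\le8t\rho^{\,i-|I|}R
\]
for all $\omega,\omega'$ beginning with $I$, where $i$ is the first position in which they differ. We claim that, when $|I|+|W|=m-1$,
\begin{equation}\label{e.gain}
\|F_W\|_{I0}^2+\|F_W\|_{I1}^2\le\Big(1-\frac{t^2}{3200}\Big)\big(\|F_{W0}\|_I^2+\|F_{W1}\|_I^2\big).
\end{equation}

We have $F_W=\frac12(F_{W0}+e^{\mathrm i\psi}F_{W1})$, where $\psi=b\Psi(\cdot,\eta_{W1})-b\Psi(\cdot,\eta_{W0})$. By hypothesis, $|\psi(\omega)-\psi(\omega')|$ lies between $t\rho^{\,i-|I|-1}$ and twice this number. Rescale so that $\|F_{W0}\|_I^2+\|F_{W1}\|_I^2=2$. Then $|F_W|\le1$ on the words beginning with $I$. On each of $I0$ and $I1$, the difference condition for $F_W$ holds with $R=\rho+\sqrt2/8\le\frac12$.

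It therefore suffices to rule out points $\omega_0,\omega_1$, beginning with $I0$ and $I1$ respectively, at both of which $|F_W|^2>1-(t/40)^2$. Given such points, put
\[
p_l=F_{W0}(\omega_l),\qquad q_l=e^{\mathrm i\psi(\omega_0)}F_{W1}(\omega_l),\qquad\theta=\psi(\omega_1)-\psi(\omega_0).
\]
The parallelogram law gives $|p_0-q_0|<t/20$ and $|p_1-e^{\mathrm i\theta}q_1|<t/20$, and it follows that $|q_0|\ge\frac12$. Since $t\le|\theta|\le2$,
\[
\frac t4\le|1-e^{\mathrm i\theta}|\,|q_0|\le\frac t{10}+|p_0-p_1|+|q_0-q_1|\le\frac t{10}+16t\rho<\frac t4 .
\]
This contradiction proves \eqref{e.gain}.

For $|W|=m$ we have $F_W=1$. Averaging \eqref{e.gain} over $I$ and $W$ and iterating gives $\EE|F_\emptyset|^2\le(1-\rho^2/3200)^m$. Since $|\EE\,e^{\mathrm ib\Psi}|\le\EE|F_\emptyset|$ and $\rho^{-m-1}\ge B|b|$, the lemma follows.
\end{proof}

Fix a base point $x_*\in X$.

\begin{prop}\label{p.fourier}
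For every small $\delta>0$ there is $c\in(0,1]$ such that the following holds for large $n$. There are integers $J$ and $L\in[n_0,n_0+O(1)]$, a finite set $\mathcal B$ of \emph{backgrounds}, and weights $w(\mathbf q)>0$ with
\[
\sum_{\mathbf q\in\mathcal B}w(\mathbf q)\ge e^{2LP-C\delta n}.
\]
For each $\mathbf q$ there are points $y^-_\omega,y^+_\eta$, indexed by $\omega,\eta\in\{0,1\}^J$, such that:
\begin{enumerate}
\item The segments $(y^-_\omega,L)$ and $(y^+_\eta,L)$ begin and end within $C\delta$ of $x_*$, and $\Phi_L(y^-_\omega)+\Phi_L(y^+_\eta)\ge\log w(\mathbf q)$.
\item Two pairs $(y^-_\omega,y^+_\eta)$ with different backgrounds have $d_L$-distance at least $\delta_0-C\delta$ in one of the two coordinates.
\item For any real functions $g_1,g_2$ and uniform $(\omega,\eta)$, the random variable
\[
R=g_1(\omega)+\Delta(f^Ly^-_\omega,y^+_\eta)+g_2(\eta)
\]
satisfies $|b|^c\,|\EE\,e^{\mathrm ibR}|=O(1)$ for $|b|\le e^{2n}$, uniformly in $\mathbf q,g_1,g_2$.
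\end{enumerate}
\end{prop}

\begin{proof}
Let $m=\lceil C_0\log(\delta^{-2})\rceil$. Choose $L'\ge m/\delta$ so large that $\rho=e^{-\lambda_0(L'+m)}$ is at most $\min(\delta,1/128)$, and that there is an $(L',\delta_0)$-separated set $\cE$ of weight at least $e^{L'(P-\delta)}$. Put $J=\lceil n_0/(L'+m)\rceil$, $L=J(L'+m)+m$ and $\mathcal B=\cE^J\times\cE^J$. Choose a unit root vector $w_0$ of $-\alpha$, where $\alpha$ is a simple root with $\alpha(H)=\lambda_0$.

Apply Lemma \ref{l.steer} with $p=x_*$ and precision $\delta^2$. As segments, take the $J$ segments in the second half of $\mathbf q$, followed by $(x_*,0)$. Take $v_j=\exp(\eta_j\delta w_0)$ for $j\le J$, and $v_{J+1}=e$. This gives $y^+_\eta=x_*\exp\upsilon_\eta$ with $\upsilon_\eta\in\fu$. The same construction for $f^{-1}$, with the first half of $\mathbf q$ and the vector $\vartheta w_0$, gives $f^Ly^-_\omega=x_*\exp\varsigma_\omega$ with $\varsigma_\omega\in\fs$. Let $\log w(\mathbf q)$ be the sum of $\Phi_{L'}$ over the $2J$ points of $\mathbf q$, minus $C\delta L$. Then (1), (2) and the bound on the total weight hold.

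In the rest of the proof, the constants in $O(\delta)$ and $O(\delta^2)$ do not depend on $\delta$. Suppose that $\eta,\eta'$ first differ in position $j$. The two products from Lemma \ref{l.steer} share their first $j-1$ factors, whose product has size $O(\delta)$. Since $\rho\le\delta$ and $\|\Ad(a^t)|_\fu\|=e^{-\lambda_0t}$, the remaining factors for $\eta$ have product
\[
\exp\big(\rho^{j-1}(\eta_j\delta w_0+O(\delta^2))\big),
\]
and similarly for $\eta'$. The same reasoning applies to $\omega,\omega'$ first differing in position $i$. Hence
\[
\upsilon_\eta-\upsilon_{\eta'}=\pm\delta\rho^{j-1}(w_0+O(\delta)),\qquad\varsigma_\omega-\varsigma_{\omega'}=\pm\delta\rho^{i-1}(\vartheta w_0+O(\delta)).
\]

By \eqref{e.deriv}, the mixed second derivative of $\Delta(\exp(-\varsigma)\exp\upsilon)$ at the origin is $d\chi([\varsigma,\upsilon])$. The functions $g_1,g_2$ do not affect mixed differences. So the mixed difference of $R$ has absolute value
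\[
\delta^2\rho^{i+j-2}\big(|d\chi([\vartheta w_0,w_0])|+O(\delta)\big).
\]
By Lemma \ref{l.span}, for small $\delta$ we can apply Lemma \ref{l.fup} to $\Psi=R$, with $B$ independent of $n$. Since $\rho^{-J}\ge e^{3n}$, this proves (3).
\end{proof}

\section{Pressure estimate for connecting orbits}\label{s.est}

\begin{thm}\label{t.connect}
Suppose that $(f,\Phi_1)$ has an ergodic equilibrium state $\mu$ with $h(\mu)>0$. Let $\gamma,\delta'>0$. For every large $n$ there is an integer $Q=O(n)$ such that, for all $x,y\in X$,
\[
\Lambda_Q(\cC(x,y))\ge e^{QP-(1+\gamma)n}.
\]
Here $\cC(x,y)$ is the set of points $xu$ such that $f^Q(xu)=ysz$, where $u\in U$, $s\in S$ and $z\in Z$ have size at most $\delta'$, and $|\chi(z)|\le3e^{-n}$.
\end{thm}

\begin{proof}
\emph{Parameters.} Choose $\delta$ much smaller than $\gamma$, $\delta'$ and $\delta_0$, and let $c$ be given by Proposition \ref{p.fourier}. Choose the $\sigma_i$ of size at most $\delta$. Then choose $\kappa$ so that $\kappa/c$ is much smaller than $\min(\gamma,1)$.

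There are sets $X_N$ with $\mu(X_N)\to1$ such that $\Phi_N\ge N\int\Phi_1\,d\mu-o(N)$ on $X_N$, and
\begin{equation}\label{e.BK}
\mu(X_N\cap B)\le e^{-Nh(\mu)+o(N)}\quad\text{for every $d_N$-ball $B$ of radius }\delta_0 .
\end{equation}
Indeed, the Brin--Katok theorem \cite{BK} gives this bound, with any prescribed loss in the exponent, for balls of a sufficiently small fixed radius about typical points. Lemma \ref{l.cover} transfers it to radius $\delta_0$. The ergodic theorem and a diagonal argument then give the sets $X_N$. Let $k$, $N$ and $E$ be given by Proposition \ref{p.spread}, and fix $\bar x\in E$.

\emph{The chain.} We apply Lemma \ref{l.shadow} to chains of segments with initial points
\[
x,\quad W_0,\ x_1,\ W_1,\ \dots,\ x_{2k},\ W_{2k},\quad y^-_\omega,\ y^+_\eta,\quad W_{2k+1},\ V,\quad y .
\]
The segments at $x$ and $y$ have length $0$. The points $x_i$ lie in $E$, and their segments have length $N$. The segments at $y^-_\omega$ and $y^+_\eta$ have length $L$, as in Proposition \ref{p.fourier}. The segments at the $W_i$ and at $V$ have length $n_0$. The total length $Q=O(n)$ does not depend on $x$ or $y$.

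We require the endpoints of the $W_i$ to be as follows, up to an error $r$:
\begin{itemize}
\item $W_0$ runs from $x$ to $\bar x\sigma_1^{-1}$;
\item $W_i$ runs from $f^N\bar x$ to $\bar x\sigma_{i+1}^{-1}$, for $0<i<2k$;
\item $W_{2k}$ runs from $f^N\bar x$ to $x_*$, and $W_{2k+1}$ runs from $x_*$ to $x_*$.
\end{itemize}
By Lemma \ref{l.crude}(2), each $W_i$ can be chosen from a separated set of weight at least $e^{n_0P-o(n)}$. For the moment, fix all the $W_i$ and a background $\mathbf q$.

\emph{The random part of the lag.} Choose the $x_i$ independently with law $\mu_E$, and choose $(\omega,\eta)$ uniformly and independently of them. The jumps adjacent to the random segments have total lag $\Sigma_1+\Sigma_2+R$. The three terms come from $x_1,\dots,x_k$, from $x_{k+1},\dots,x_{2k}$ and from $(\omega,\eta)$, so they are independent. Let $\nu_1,\nu_2$ be the measures which Proposition \ref{p.spread} provides for $\Sigma_1,\Sigma_2$, and let $\nu_3$ be the law of $R$.

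Fix a smooth probability density $\phi$ supported in $[-1,1]$, and put $\phi_\eps(t)=\eps^{-1}\phi(t/\eps)$. Let
\[
p=(\nu_1*\phi_\eps)*(\nu_2*\phi_\eps)*\nu_3 .
\]
For $l=1,2$ we have $\|\nu_l*\phi_\eps\|_2^2\le\|\nu_l*\phi_\eps\|_\infty=O(e^{\kappa n})$. On $|b|\le e^{2n}$, we use Proposition \ref{p.fourier}(3), the Cauchy--Schwarz inequality and Plancherel's theorem. On $|b|>e^{2n}$, we use the rapid decay of $\hat\phi$. Together these give
\[
\int|b|^c\,|\hat p(b)|\,db=O(e^{\kappa n}).
\]
So $p$ is $c$-H\"older with constant $O(e^{\kappa n})$. It has integral at least $\frac14$ and is supported in $[-C\delta,C\delta]\subset[-\frac12,\frac12]$. Hence there is $t_0$ with $|t_0|\le C\delta$ such that $p(t)\ge\frac18$ for $|t-t_0|\le e^{-2\kappa n/c}$. For all such $t$,
\begin{equation}\label{e.hit}
\operatorname{Prob}\big(|\Sigma_1+\Sigma_2+R-t|\le2\eps\big)\ge\frac{\eps}{8\|\phi\|_\infty}.
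\end{equation}

\emph{The choice of $V$.} Put $t_1=-t_0-\Delta(x,W_0)$. We require $V$ to run from $f^{n_0}W_{2k+1}$ to $y\exp(t_1Y)$, up to an error $e^{-3\kappa n/c}$. By Lemma \ref{l.crude}(2), it can be chosen from a separated set of weight at least $e^{n_0P-C\kappa n/c}$. For every such $V$, the three non-random jumps have total lag $-t_0+O(e^{-3\kappa n/c})$. By \eqref{e.hit}, the total lag of the chain lies in $[-2\eps,2\eps]$ with probability at least a constant times $\eps$.

Fix a value of $(\omega,\eta)$ for which the conditional probability of this event is at least as large. Among the successful tuples $(x_1,\dots,x_{2k})$, take a maximal family in which any two have $d_N$-distance at least $\delta_0$ in some coordinate. By \eqref{e.BK} and the bound $\mu(E)\ge e^{-o(n)}$, this family has at least $\eps e^{2kNh(\mu)-o(n)}$ members. Since $\mu$ is an equilibrium state, the sum of $\prod_ie^{\Phi_N(x_i)}$ over the family is at least $\eps e^{2kNP-o(n)}$.

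\emph{Summing the weights.} Every jump has size at most $C\delta$. Every jump up to the beginning of $W_{2k}$ is within $Cr$ of $S$, so it satisfies $|z(g)|\le Cr$. There are five later jumps. Thus Lemma \ref{l.shadow} applies with $C\delta$ in place of $\delta$, and its error in the lag is $O(e^{-3n})$. Each successful chain gives a point of $\cC(x,y)$.

Shadowing changes the integral of $\ph$ by $O(1)$ up to the end of $W_{2k}$. The rest of the chain has length at most $Cn$, so there it changes the integral by at most $C\delta n$. Now let the $W_i$, the background, $V$ and the tuple all vary. The resulting points are $(Q,\delta_0/2)$-separated, and their total weight is at least
\[
\exp\big(QP-n-C\delta n-C\kappa n/c-o(n)\big).
\]
By the choice of $\delta$ and $\kappa$, this proves the theorem.
\end{proof}

\section{Uniqueness in the fibers of the product system}\label{s.unique}

\subsection{Switching between two measures}

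\begin{prop}\label{p.unique}
Let $\mu$ be an ergodic equilibrium state for $(f,\Phi_1)$ with $h(\mu)>0$. There is at most one ergodic $(f\times f)$-invariant measure $\omega$ with first marginal $\mu$ such that
\begin{equation}\label{e.rel}
h(\omega)-h(\mu)+\int\Phi_1(y)\,d\omega(x,y)=P .
\end{equation}
\end{prop}

\begin{proof}
Suppose that $\omega_0\ne\omega_1$ are two such measures. Choose a continuous function $\psi$ on $X\times X$ with $\int\psi\,d\omega_l=l$ for $l=0,1$. Put
\[
\gamma=\frac\beta2,\qquad\zeta=\frac{1+\gamma}{1+\beta}<1,\qquad\eta=\frac{1-\zeta}2 .
\]
Fix $K$ so large that $K-(K+1)(\zeta+\eta)>C_1$. Choose $\delta'$ small compared with $\delta_0$ and the modulus of continuity of $\psi$. For a large integer $T$, let $n=\lceil(\log T)/(1+\beta)\rceil$ and $\eps=e^{-n}$. Let $Q=O(\log T)$ be given by Theorem \ref{t.connect}.

\emph{Schedules.} A \emph{schedule} is a sequence $s_0,\dots,s_{K+1}$, where $s_0=0$, $s_{K+1}=(2K+2)T$, and $s_i$ is a multiple of $Q+n$ in $[2iT,(2i+1)T]$ for $1\le i\le K$. There are $T^{K-o(1)}$ schedules. For $0\le i\le K$, block $i$ is the time interval $[s_i+Q,s_{i+1}]$. Its length $L_i$ lies in $[T/2,3T]$. Its \emph{type} is $i\bmod2$.

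Fix $x\in X$ and a schedule. For a block $i$ of type $l$, put $x_i=f^{s_i+Q}x$. Let $E_i$ be the set of $y$ with the following property: for all $n\le q\le L_i$, the averages of $\psi(f^jx_i,f^jy)$ over the first $q$ and over the last $q$ integers $j\in[0,L_i)$ are within $\frac14$ of $l$. Put
\[
p_i=\omega_l^{x_i}(E_i),\qquad F_i=H_{\omega_l^{x_i}}(\cA_{L_i})+\int\Phi_{L_i}\,d\omega_l^{x_i}-L_iP .
\]

Choose $x$ with law $\mu$, and choose the schedule uniformly and independently. By the ergodic theorem for $f\times f$ and its inverse, $p_i\to1$ in probability as $T\to\infty$. By Lemma \ref{l.adapted}(2) and \eqref{e.rel}, we have $\EE F_i\ge0$. By Lemmas \ref{l.adapted}(1) and \ref{l.crude}(1), we have $F_i\le C\log T$. Hence
\[
\sum_{i=0}^KF_i\ge-\eta(K+1)\log T
\]
with probability at least $\eta/(C+\eta)$.

We can therefore fix $x$ so that, for a fraction of schedules bounded below independently of $T$, this inequality holds and every $p_i$ is $1-o(1)$. Call these schedules \emph{good}. For a good schedule, each $|F_i|$ is $O(\log T)$. So Lemmas \ref{l.adapted}(1) and \ref{l.crude}(1) give $\log\Lambda_{L_i}(E_i)-L_iP\ge F_i-o(\log T)$. Thus there are $(L_i,\delta_0)$-separated sets $\cE_i\subset E_i$ with
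\begin{equation}\label{e.blocks}
\prod_{i=0}^K\ \sum_{y\in\cE_i}e^{\Phi_{L_i}(y)-L_iP}\ge T^{-\eta(K+1)-o(1)}.
\end{equation}

\emph{Gluing.} Fix a good schedule and start with any point of $X$. For $i=0,\dots,K$ in turn, we do the following. Let $p$ be the position of the current orbit at time $s_i$. Choose $y_i\in\cE_i$ and put $y_i^*=y_i\exp(\pm3\eps Y)$, where the sign is that of $(Y\Phi_{L_i})(y_i)$, or arbitrary if this vanishes. By Theorem \ref{t.connect}, the set $\cC(p,y_i^*)$ has a $(Q,\delta_0)$-separated subset of weight at least $T^{-\zeta-o(1)}e^{QP}$. Choose a point $pu$ in this subset, and correct the orbit at time $s_i$ by $u$.

The final orbit stays within $C\delta'$ of each chosen connection and of each segment $(y_i,L_i)$. By \eqref{e.center}, its integral over block $i$ is $\Phi_{L_i}(y_i\exp(tY))+O(1)$, where $|t|\le6\eps$ and $t\,(Y\Phi_{L_i})(y_i)\ge0$. Since $T\eps^{1+\beta}\le1$, the inequality \eqref{e.taylor} shows that this integral is at least $\Phi_{L_i}(y_i)-O(1)$. By \eqref{e.blocks}, the orbits obtained from one good schedule have total weight at least
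\[
T^{-(K+1)(\zeta+\eta)-o(1)}\,e^{(2K+2)TP}.
\]

\emph{Separation.} Two orbits with the same schedule are $\delta_0/2$ apart at some time during the block or connection corresponding to the first choice in which they differ.

Now take two different schedules, with $s_i<s_i'$ for some $i$. The interval $[s_i+Q,s_i')$ has length at least $n$. It is an initial part of block $i$ for the first schedule, and a final part of block $i-1$ for the second. These blocks have different types. So at some time $j$ in this interval, the values of $\psi(f^jx,\cdot)$ on the two shadowed segments differ by at least $\frac12$. By the choice of $\delta'$, the two glued orbits are at least $\delta'$ apart at that time.

The orbits from all good schedules thus form a $((2K+2)T,\delta')$-separated set, and
\[
\Lambda_{(2K+2)T}(X)\ge T^{K-(K+1)(\zeta+\eta)-o(1)}\,e^{(2K+2)TP}.
\]
For large $T$, this contradicts Lemma \ref{l.crude}(1).
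\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
Some $f$-ergodic component $\mu$ of the given measure is an equilibrium state for $(f,\Phi_1)$ with positive entropy. Let $\nu$ be any ergodic equilibrium state for $(f,\Phi_1)$. A joining of $\mu$ and $\nu$ has entropy at most $h(\mu)+h(\nu)$. If it attains this value, then almost every ergodic component is a joining which also attains it, and so satisfies \eqref{e.rel}. By Proposition \ref{p.unique}, all such joinings, for all choices of $\nu$, are the same measure.

Applying this to $\mu\times\nu$ and $\mu\times\mu$ gives $\nu=\mu$. So $\mu$ is the unique equilibrium state for $f$, and hence for the flow. Applying it to $\mu\times_\Pi\mu$ and $\mu\times\mu$ shows that $\Pi$ is trivial. By \S\ref{s.K}, the flow has the $K$-property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The map $\mu\mapsto\tau\mu/\int\tau\,d\mu$ is a bijection between the invariant probability measures of the two flows. By Abramov's formula \cite{Ab}, the image of $\mu$ has entropy $h(\mu)/\int\tau\,d\mu$. Let $h_\tau$ be the supremum of this ratio. It is positive because Haar measure has positive entropy. Then $P(-h_\tau\tau)=0$, and the measures of maximal entropy correspond exactly to the equ
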